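# Curvatures of $q$-difference operators and Lück's approximation conjecture for $L^2$-torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The integral group ring of the Heisenberg group is a ring of $q$-difference operators. We compare the Fuglede–Kadison determinant of such an operator with its curvatures at roots of unity. We deduce that Lück's conjecture relating $L^2$-torsion to the growth of torsion in homology is false, even for the universal cover of a finite aspherical complex. For a single such complex, the growth rate takes every value in $(0,\log 2]$ as the tower of covers varies.

In the last part we prove an analogue of Kronecker's theorem for the Heisenberg group. Up to cyclotomic factors in $q$, an operator has determinant one if and only if, for almost all primes $p$, its curvature polynomial at a $p$-th root of unity equals its specialization at $q=1$.

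## Introduction

This paper applies the arithmetic theory of $q$-difference equations to the approximation of $L^2$-invariants. Di Vizio and Hardouin [DH] study an equation with a parameter $q$ through its *curvatures*, the $N$-th iterates of the equation at roots of unity of order $N$. They pass from these local data to a global statement by the product formula. We use the same approach to study Fuglede–Kadison determinants.

A *residual chain* in a group $G$ is a decreasing sequence $(G_i)$ of normal subgroups of finite index with trivial intersection. By Lück's approximation theorem, the normalized Betti numbers along such a chain converge to the $L^2$-Betti numbers. The corresponding prediction for determinants and torsion is the following (see [Lü02, Question 13.52], [Lü13, Conjecture 1.11] and [Lü16]).

**Conjecture 1 (Lück).** *Let $(G_i)$ be a residual chain in $G$.*

*(a) Let $M$ be a matrix over $\mathbb ZG$, and let $\det' M_i$ be the product of the nonzero singular values of the operator it induces over $\mathbb C[G/G_i]$. Then*
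$$\frac{\log\det' M_i}{[G:G_i]}\longrightarrow\log{\det}_{\mathcal NG}M.$$

*(b) Let $\overline K\to K$ be a $G$-covering of a finite connected complex, all of whose $L^2$-Betti numbers vanish. Then*
$$\sum_k(-1)^k\frac{\log|\operatorname{tors}H_k(G_i\backslash\overline K;\mathbb Z)|}{[G:G_i]}\longrightarrow\rho^{(2)}(\overline K).$$

The conjecture holds for $G=\mathbb Z$; see [Di] for results on $\mathbb Z^d$. The case of most interest is (b) for the universal cover of an aspherical complex, which includes the predicted growth of torsion in arithmetic groups [BV]. In that case it is known for many groups whose torsion grows subexponentially [Lü13, ABFG]. Avramidi, Okun and Schreve [AOS] disproved a stronger, degree-by-degree prediction for closed manifolds, using right-angled Artin groups. Their argument leaves the alternating sum untouched, and Okun and Schreve [OS] proved that right-angled Artin groups do satisfy (b).

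Our main result is the following.

**Theorem 2 (cf. Theorem 3.1 below).** *There is a finite aspherical complex $K$, with residually finite fundamental group $G$, whose universal cover is $L^2$-acyclic with $\rho^{(2)}(\widetilde K)=\log2$, and which has the following property. For every $c\in(0,\log 2]$ there is a residual chain $(G_i)$ such that*
$$\lim_i\frac{\log|\operatorname{tors}H_k(G_i;\mathbb Z)|}{[G:G_i]}=\begin{cases}c&\text{if }k=2,\\0&\text{if }k\ne2.\end{cases}$$
*There is also a residual chain for which the limit does not exist in degree $2$.*

The construction starts from the Heisenberg group
$$\Gamma=\langle x,y,q\mid yx=qxy,\ q\text{ central}\rangle .$$
An element $f(q,x,y)$ of $\mathbb Z\Gamma$ is a $q$-difference operator. For each root of unity $\zeta$, its curvature has a characteristic polynomial $P_\zeta(X,Y)$. The determinant of $f$ is governed by the Mahler measures of these polynomials. A congruence quotient of $\Gamma$, on the other hand, evaluates many of them at the single point $(1,1)$. This discrepancy already refutes (a).

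**Theorem 3 (cf. Theorem 2.3 and Corollary 2.4 below).** *The element $y-2(1-x)$ has Fuglede–Kadison determinant $2$. Along suitable residual chains of $\Gamma$, its normalized logarithmic determinants converge to any prescribed number in $(0,\log2]$.*

The computation behind Theorem 3 is elementary and may have been noticed independently. Theorem 2 needs a further construction, because $\Gamma$ itself has neither $L^2$-torsion nor exponential torsion growth.

In the last section we use the curvatures at all roots of unity together. By theorems of Kronecker and Boyd [Bo], a commutative integer polynomial has logarithmic Mahler measure zero exactly when it is, up to a unit, a product of cyclotomic polynomials in monomials. Lind and Schmidt [LS] ask for a characterization of the elements of $\mathbb Z\Gamma$ whose principal algebraic action has entropy zero. By [LT], these are the elements of determinant one.

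**Theorem 4 (cf. Theorem 4.1 below).** *Let $f\in\mathbb Z\Gamma$ be divisible by no cyclotomic polynomial in $q$. Then $\det f=1$ if and only if*
$$P_\zeta(X,Y)=f(1,X,Y)$$
*for almost all primes $p$ and all roots of unity $\zeta$ of order $p$.*

We add three comments.

*Related methods.* The polynomials $P_\zeta$, the lower bound by vertex coefficients, and determinants of first-order operators appear in [LS]. The link with Lyapunov exponents is in [De]. The fact that a right-angled Artin group records the homology of its defining complex comes from [DL, AOS, OS]. We use it equivariantly, for a graph-wreath product in the sense of [KM].

*Congruence towers.* Conjecture 1(a) also fails for the principal congruence subgroups of level $p^i$ in $\mathrm{SL}_3(\mathbb Z)$; see Remark 2.5.

*Closed manifolds.* The complex $K$ can be thickened to a compact aspherical manifold with boundary. We do not obtain a closed one. The conjecture for closed aspherical manifolds, in particular for hyperbolic $3$-manifolds, is not decided here.

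## 1. Notation and definitions

**1.1. The group ring.** We write a nonzero $f\in\mathbb Z\Gamma$ as
$$f=\sum_{v=(i,j)}c_v(q)\,x^iy^j,\qquad c_v\in\mathbb Z[q^{\pm1}].$$
Its Newton polygon $\Delta$ is the convex hull of the $v$ with $c_v\neq0$. For $\xi\in\mathbb R^2$ we put $h(\xi)=\max_{v\in\Delta}\langle v,\xi\rangle$. The ring $\mathbb Z\Gamma$ is a domain.

We denote by $\mathbb T$ the unit circle with its Haar probability measure, and by $m(\cdot)$ the logarithmic Mahler measure.

**1.2. The $q$-difference system.** Up to a power of $y$, we have $f=\sum_{j=0}^da_j(q,x)y^j$ with $a_0a_d\ne0$. Let $A(x)$ be the companion matrix of the equation $\sum_ja_j(q,x)U(q^jx)=0$. Its iterates are
$$A_n(x)=A(q^{n-1}x)\cdots A(qx)A(x).$$
Once $a_d$ is inverted, elementary operations transform the matrix $y-A$ into $\operatorname{diag}(1,\dots,1,a_d^{-1}f)$. Moreover,
$$y-A=y(1-T),\qquad T=y^{-1}A,\qquad T^n=y^{-n}A_n.\tag{1.1}$$
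If $d=0$, these matrices are empty and have determinant $1$.

**1.3. Curvatures.** Let $\zeta$ be a root of unity of order $N$. For $u,w\in\mathbb C^\times$, let $\Gamma$ act on the space with basis $(e_k)_{k\in\mathbb Z/N}$ by
$$q\,e_k=\zeta e_k,\qquad x\,e_k=\zeta^ku\,e_k,\qquad y\,e_k=w\,e_{k-1}.\tag{1.2}$$
Up to isomorphism, this representation depends only on $X=u^N$ and $Y=w^N$. The determinant of $f$ in it is a Laurent polynomial
$$P_\zeta(X,Y)\in\mathbb Z[\zeta][X^{\pm1},Y^{\pm1}]$$
supported in $\Delta$. It is nonzero whenever $f(\zeta,x,y)\neq0$, as one sees from a vertex coefficient. Galois conjugate roots of unity give conjugate polynomials, and $P_1=f(1,X,Y)$.

The matrix $T$ is block cyclic in (1.2). So if $a_d(\zeta,\cdot)\neq0$, then
$$P_\zeta(X,Y)=\pm\prod_{k=0}^{N-1}a_d(\zeta,\zeta^ku)\cdot\det\bigl(Y-A_N(u)\bigr).\tag{1.3}$$
The matrix $A_N$ at $q=\zeta$ is the curvature considered in [DH, §1]. We call $P_\zeta$ the *curvature polynomial* of $f$.

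**1.4. Determinants.** In a von Neumann algebra with a finite trace $\tau$, we put $\log\det g=\tau(\log|g|)\in[-\infty,\infty)$. We use two standard facts.

- If $g(z)$ is holomorphic in $z$, then $\log\det g(z)$ is subharmonic [Br, §3].
- The determinant extends multiplicatively to the algebra of affiliated operators with $\tau(\log^+|g|)<\infty$ [HS, §2]. It is monotone on positive operators.

For $\omega\in\mathbb T$, let $\tau_\omega$ be the trace on $\mathbb C\Gamma/(q-\omega)$ given by the coefficient of $x^0y^0$. In the associated von Neumann algebra we set
$$f_{\omega,\xi}=f(\omega,e^{\xi_1}x,e^{\xi_2}y),\qquad R_\omega(\xi)=\log\det f_{\omega,\xi}.$$
The canonical trace of $\Gamma$ is the average of the $\tau_\omega$. For $\zeta$ of order $N$, the trace $\tau_\zeta$ is the average over $(u,w)\in\mathbb T^2$ of the normalized traces of (1.2). Therefore
$$\log\det f=\int_{\mathbb T}R_\omega(0)\,d\omega,\qquad R_\zeta(\xi)=\frac1N\,m\bigl(P_\zeta(e^{N\xi_1}X,e^{N\xi_2}Y)\bigr).\tag{1.4}$$

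## 2. Determinants and curvatures

### Bounds for the determinant

**Lemma 2.1.** *Suppose that no vertex coefficient $c_v$ vanishes at $\omega$. Then, for every vertex $v$ of $\Delta$ and every $\xi\in\mathbb R^2$,*
$$\log|c_v(\omega)|+\langle v,\xi\rangle\le R_\omega(\xi)\le R_\omega(0)+h(\xi).$$
*In particular, $\log\det f\ge m(c_v)\ge0$.*

*Proof.* For $\xi$ in a nonempty open set, far inside the normal cone of $v=(i,j)$, we can write
$$f_{\omega,\xi}=c_v(\omega)e^{\langle v,\xi\rangle}x^iy^j(1-g),\qquad\|g\|<1.$$
The exponents of $g$ lie in an open half-plane, so $\tau_\omega(g^n)=0$ for all $n\geq1$. Hence $\det(1-g)=1$, and the first inequality is an equality on this open set.

For complex $\xi$, the function $R_\omega$ is plurisubharmonic. It is independent of $\operatorname{Im}\xi$, because rotating $x$ and $y$ preserves the trace. It is therefore convex on $\mathbb R^2$, which gives the first inequality everywhere.

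Finally, the convex function $t\mapsto R_\omega(t\xi)$ is at most $t\,h(\xi)+O(1)$ for $t\geq0$. Its slopes are thus at most $h(\xi)$, which gives the second inequality. ∎

We now discard the finitely many $\omega$ at which $a_0a_d$ vanishes identically in $x$. For $q=\omega$ we put
$$\lambda_k(\omega)=\lim_n\frac1n\int_{\mathbb T}\log\|\wedge^kA_n(u)\|\,du,\qquad \Theta(\omega)=m(a_d(\omega,\cdot))+\max_{0\le k\le d}\lambda_k(\omega).$$

**Lemma 2.2.**

1. *If $\omega$ is not a root of unity, then $R_\omega(0)\le\Theta(\omega)$.*
2. *If $\zeta$ has order $N$, then $\Theta(\zeta)\le m(P_\zeta)/N$.*

*Proof.* By §1.2, we have $R_\omega(0)=m(a_d(\omega,\cdot))+\log\det(1-T)$. Rotating $y$ shows that $\det(1-\eta T)$ does not depend on $\eta\in\mathbb T$. Taking the product over $\eta^n=1$ gives
$$\det(1-T)^n=\det(1-T^n).$$
By (1.1), $|1-T^n|^2\le2(1+A_n^*A_n)$. Hence
$$n\log\det(1-T)\le d\log2+\int_{\mathbb T}\max_k\log\|\wedge^kA_n(u)\|\,du .$$
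If $\omega$ is not a root of unity, rotation by $\omega$ is ergodic. By Kingman's theorem, $\frac1n\log\|\wedge^kA_n\|$ then converges in $L^1$ to $\lambda_k(\omega)$. This proves (1).

At $q=\zeta$ we have $A_{jN}=A_N^j$. So $N\lambda_k(\zeta)$ is the integral of the logarithm of the spectral radius of $\wedge^kA_N(u)$. This is at most $\int\sum_\mu\log^+|\mu|\,du$, where $\mu$ runs over the eigenvalues of $A_N(u)$. Jensen's formula in the variable $Y$, applied to (1.3), gives (2). ∎

### Finite quotients

From here until the end of §3 we take
$$f=y-2(1-x).$$
Then $A(x)=2(1-x)$. At a root of unity of order $N$ the curvature is $2^N(1-x^N)$, so
$$P_\zeta(X,Y)=\pm\bigl(Y-2^N(1-X)\bigr).\tag{2.1}$$

For $n\mid a$, let $\Gamma(a,n)$ be the subgroup generated by $x^a$, $y^a$ and $q^n$. It is normal of index $a^2n$. Let $f_{a,n}$ be right multiplication by $f$ on $\mathbb Z[\Gamma/\Gamma(a,n)]$. We put
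$$\delta(\Gamma(a,n))=\frac{\log|\det f_{a,n}|}{a^2n},\qquad \sigma(n)=\frac1{n^2}\sum_{N\mid n}N\varphi(N)=\prod_{p^k\|n}\frac{p+p^{-2k}}{p+1},$$
where $\varphi$ is Euler's function.

**Theorem 2.3.** *We have $\det f=2$, and $\det f_{a,n}\ne0$ for all $n\mid a$. If $n\to\infty$ with $a\le n^2$, then*
$$\delta(\Gamma(a,n))=\Bigl(1-\frac na\,\sigma(n)\Bigr)\log2+o(1).$$

*Proof.* Lemma 2.1 gives $\det f\ge2$. Since $\lambda_1=m(2(1-x))=\log2$, Lemma 2.2 and (1.4) give $\det f\leq2$.

The irreducible representations of $\Gamma/\Gamma(a,n)$ are the representations (1.2) with $\zeta^n=1$ and $X^{a/N}=Y^{a/N}=1$, where $N$ is the order of $\zeta$. Indeed, these are irreducible and pairwise non-isomorphic, and the squares of their dimensions add up to $a^2n$. At these points (2.1) is nonzero, because $Y$ is an algebraic unit and $2^N(1-X)$ is not.

Each of these representations occurs $N$ times in the regular one. Hence
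$$\delta(\Gamma(a,n))=\frac1n\sum_{\zeta^n=1}\beta_\zeta,\qquad \beta_\zeta=\frac1N\Bigl(\frac Na\Bigr)^2\sum_{X^{a/N}=Y^{a/N}=1}\log|Y-2^N(1-X)|.$$
The product of the numbers $Y-2^N(1-X)$ in this sum is a nonzero rational integer. Thus $0\le\beta_\zeta\le\log5$. At most $(\log a)^4=o(n)$ roots $\zeta$ have $N\le(\log a)^2$, so we may ignore them.

Suppose that $N>(\log a)^2$. The terms with $X=1$ vanish, and they form a proportion $N/a$ of all terms. If $X\ne1$, then $1/a\le|1-X|\le2$, and the term equals $N\log2+O(\log a)$. Therefore
$$\beta_\zeta=\Bigl(1-\frac Na\Bigr)\log2+o(1)$$
uniformly. Summing over $\zeta$ proves the formula. ∎

**Corollary 2.4.** *For every $c\in(0,\log2]$ there is a residual chain $(\Gamma_i)$, made of subgroups $\Gamma(a,n)$, such that $\delta(\Gamma_i)\to c$. There is also such a chain for which $\delta(\Gamma_i)$ has no limit.*

*Proof.* The series $\sum_p\log(1+1/p)$ diverges and its terms tend to $0$. So there is a nonempty set $S$ of primes with
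$$\prod_{p\in S}\frac p{p+1}=1-\frac c{\log2}.$$
Take $\Gamma_i=\Gamma(n_i,n_i)$ with $n_i=\prod_{p\in S,\ p\le i}p^i$. Then $\sigma(n_i)$ tends to this product.

For the second claim, let $n_i=2^{2^i}$ and consider the chain
$$\cdots\supset\Gamma(n_i,n_i)\supset\Gamma(n_i^2,n_i)\supset\Gamma(n_{i+1},n_{i+1})\supset\cdots.$$
Along it, $\delta$ accumulates at both $\frac13\log2$ and $\log 2$. ∎

**Remark 2.5.** View $\Gamma$ as the upper unitriangular subgroup of $\mathrm{SL}_3(\mathbb Z)$. The principal congruence subgroup of level $p^i$ meets it in $\Gamma(p^i,p^i)$. Normalized determinants are unchanged by induction from a subgroup. So along this congruence tower the limit for $f$ is $\frac{\log 2}{p+1}$ rather than $\log2$.

## 3. Main result

Theorem 2 follows from Corollary 2.4 and the next statement.

**Theorem 3.1.** *There is a residually finite group $G$ with a finite classifying space $K$ such that:*

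1. *$\widetilde K$ is $L^2$-acyclic and $\rho^{(2)}(\widetilde K)=\log2$.*
2. *For every residual chain $(\Gamma_i)$ made of subgroups $\Gamma(a,n)$, there is a residual chain $(G_i)$ in $G$ with*
$$\frac{\log|\operatorname{tors}H_k(G_i;\mathbb Z)|}{[G:G_i]}=\begin{cases}\delta(\Gamma_i)+o(1)&\text{if }k=2,\\o(1)&\text{if }k\ne2.\end{cases}$$

The proof has five steps. We construct $G$ (Step 1) and compare a free resolution of $\mathbb Z$ over $\mathbb ZG$ with the operator $f$ (Step 2). The comparison computes the $L^2$-torsion (Step 3) and the torsion in large cyclic covers (Step 4). We then assemble the chain (Step 5).

### Step 1: the group

Let $B$ be the Heisenberg nilmanifold, a closed aspherical $3$-manifold with fundamental group $\Gamma$. Wedge it with a circle, whose generator we call $z$, and attach a $2$-cell along the word
$$(yzy^{-1})\,z^{-2}\,(xz^2x^{-1}).$$
Replace the result by a homotopy equivalent finite simplicial complex, and subdivide it barycentrically. Let $L$ be the $\Gamma$-cover defined by $z\mapsto1$.

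The complex $L$ is flag and locally finite. The group $\Gamma$ acts freely on its simplices, with finitely many orbits. The universal cover of $B$ is contractible, and the boundary of the added $2$-cell is $f$ times the added $1$-cell. Since $\mathbb Z\Gamma$ is a domain,
$$\widetilde H_1(L)=\mathbb Z\Gamma/\mathbb Z\Gamma f,\qquad\widetilde H_k(L)=0\quad(k\ne1).\tag{3.1}$$

Let $\mathcal A$ be the right-angled Artin group of $L$. It is generated by the vertices of $L$, and adjacent vertices commute. We set
$$G=\mathcal A\rtimes\Gamma.$$

The Salvetti complex of $\mathcal A$ has one vertex, and one $(j+1)$-cell for each $j$-simplex of $L$. Its universal cover $E$ is contractible because $L$ is flag. This is [CD] for finite $L$, and our case follows by taking an increasing union over finite full subcomplexes.

The group $G$ acts on $E$ with finitely many orbits of cells. The vertex stabilizers are conjugates of $\Gamma$, and all other cell stabilizers are trivial. A group acting in this way on a contractible complex has a finite classifying space as soon as its cell stabilizers do [Ge, §7.3]. This gives $K$.

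Let $(\Gamma_i)$ be a residual chain in $\Gamma$. Let $\mathcal A_i$ be the right-angled Artin group of the finite graph $\Gamma_i\backslash L^{(1)}$, with loops and repeated edges discarded. There is a natural map
$$\pi_i:G\longrightarrow\mathcal A_i\rtimes(\Gamma/\Gamma_i).$$
For large $i$, any given finite full subgraph of $L^{(1)}$ maps isomorphically onto a full subgraph of the quotient. The Artin group of a full subgraph is a retract. Hence
$$g\ne1\ \Longrightarrow\ \pi_i(g)\ne1\ \text{ for all large }i.\tag{3.2}$$
Finitely generated right-angled Artin groups are linear, hence residually finite. So $G$ is residually finite.

### Step 2: a resolution

**Lemma 3.2.** *There are finite based free $\mathbb ZG$-complexes $C$ and $D$, and a chain map $\phi:C\to D$, such that:*

1. *$C$ is a resolution of $\mathbb Z$;*
2. *$D$ is chain homotopy equivalent to $\mathbb ZG\xrightarrow{\ \cdot f\ }\mathbb ZG$, placed in degrees $3$ and $2$;*
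3. *each $\phi_k$ is a square diagonal matrix, whose diagonal entries are (possibly empty) products of elements $v-1$ with $v$ a vertex of $L$.*

*Proof.* Let $\Sigma$ be the simplicial chain complex of $L$, and let $D'=\mathbb ZG\otimes_{\mathbb Z\Gamma}\Sigma$. Let $C'$ be the same graded module, with differential in positive degrees
$$\partial\bigl(g\otimes[v_0,\dots,v_j]\bigr)=\sum_i(-1)^i\,g(v_i-1)\otimes[v_0,\dots,\widehat{v_i},\dots,v_j].$$
Define $\phi':C'\to D'$ by
$$\phi'\bigl(g\otimes[v_0,\dots,v_j]\bigr)=g(v_0-1)\cdots(v_j-1)\otimes[v_0,\dots,v_j].$$
Both formulas are compatible with the tensor product over $\mathbb Z\Gamma$, because conjugation by $\Gamma$ permutes the generators as $\Gamma$ permutes the vertices. The vertices of a simplex commute, so $\phi'$ is a chain map.

By the formula for the boundary of a cube, the cellular chain complex of $E$ is the mapping cone of
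$$C'\xrightarrow{\ \phi'\ }D'\longrightarrow\mathbb ZG\otimes_{\mathbb Z\Gamma}\mathbb Z,$$
where the second map is induced by the augmentation of $\Sigma$.

Let $F\to\mathbb Z$ be a finite free resolution over $\mathbb Z\Gamma$, and lift the augmentation to a chain map $r:\Sigma\to F$. Put
$$C=\operatorname{Cone}\bigl((1\otimes r)\circ\phi'\bigr),\qquad D=\operatorname{Cone}(1\otimes r),\qquad\phi=\mathrm{id}\oplus\phi'.$$
Since $\mathbb ZG$ is free over $\mathbb Z\Gamma$, the complex $C$ is quasi-isomorphic to the chain complex of $E$. This gives (1).

By (3.1), the only homology of the free complex $\operatorname{Cone}(r)$ is $\mathbb Z\Gamma/\mathbb Z\Gamma f$, in degree $2$. So this complex is homotopy equivalent to the two-term resolution given by $f$. Induction to $G$ gives (2).

For (3), use a basis of $F$ together with representatives of the orbits of simplices. ∎

### Step 3: the $L^2$-torsion

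The $L^2$-torsion of an $L^2$-acyclic finite based free complex is $-\sum_k(-1)^k\log\det\partial_k$, each determinant being taken on the orthogonal complement of the kernel. Over a residually finite group it is always defined, and it depends only on the chain homotopy type. If two terms of a based short exact sequence are $L^2$-acyclic, then so is the third, and the torsion is additive. For these facts see [Lü02, Theorem 3.35 and Chapter 13].

Each vertex $v$ has infinite order in $G$. So $v-1$ is injective with dense image on $\ell^2G$, and it has determinant $1$. The same is then true of every $\phi_k$.

Truncating $C$ and $D$ degree by degree filters $\operatorname{Cone}(\phi)$, and the successive quotients are the two-term complexes given by the $\phi_k$. Hence $\operatorname{Cone}(\phi)$ is $L^2$-acyclic with zero torsion. The complex $D$ is $L^2$-acyclic, since $\det f>0$. It follows that $C$ is $L^2$-acyclic and
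$$\rho^{(2)}(\widetilde K)=\rho^{(2)}(C)=\rho^{(2)}(D)=\log\det f=\log2.$$
This proves the first assertion of Theorem 3.1.

### Step 4: cyclic covers

Let $\chi:G\to\mathbb Z$ send every vertex of $L$ to $1$ and $\Gamma$ to $0$. The next statement is an instance of the relation between cyclic covers and Mahler measure (cf. [SW]). We prove it directly.

**Proposition 3.3.** *Let $G'$ be a normal subgroup of $G$ of finite index $s$, with $G'\cap\Gamma=\Gamma(a,n)$. Put $\delta=\delta(\Gamma(a,n))$. For a prime $\ell\nmid s$, let $G'_\ell=G'\cap\chi^{-1}(\ell\mathbb Z)$. Then $[G:G'_\ell]=s\ell$ and, as $\ell\to\infty$,*
$$\log|\operatorname{tors}H_k(G'_\ell;\mathbb Z)|=\begin{cases}s\ell\,\delta+O(\log\ell)&\text{if }k=2,\\O(\log\ell)&\text{if }k\ne2.\end{cases}$$

*Proof.* Let $Q=G/G'$ and $\Lambda=\mathbb Z[t^{\pm1}]$. Tensor $C$ and $D$ with $\mathbb Z[Q\times\mathbb Z]=\Lambda[Q]$, using $\chi$ for the second factor. We obtain finite free $\Lambda$-complexes $\overline C$ and $\overline D$. Since $\ell\nmid s$, the map $G\to Q\times\mathbb Z/\ell$ is onto. Hence
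$$H_*(G'_\ell;\mathbb Z)=H_*\bigl(\overline C/(t^\ell-1)\bigr).$$

Let $W$ be the cokernel of $f$ on $\mathbb Z[Q]$. The ring $\mathbb Z[Q]$ is free over $\mathbb Z[\Gamma/\Gamma(a,n)]$, so $W$ is finite of order $\nu=e^{s\delta}$. Since $\chi(\Gamma)=0$, the only homology of $\overline D$ is $W\otimes\Lambda$, in degree $2$.

The image of $v-1$ in $\Lambda[Q]$ divides $t^s-1$. So $\phi$ becomes an isomorphism once $t^s-1$ is inverted. Consequently, for some $b$, all the modules $M_k=H_k(\overline C)$ are killed by $\nu(t^s-1)^b$.

Write $\Phi_d$ for the $d$-th cyclotomic polynomial. Each $M_k$ has a finite filtration whose quotients are of three kinds:

- $\Lambda/p\Lambda$, with $p$ prime. Here $\Phi_\ell$ is injective, with cokernel of order $p^{\ell-1}$.
- $\Lambda/(\Phi_d)$, with $d\mid s$. Here $\Phi_\ell$ acts as $\ell$ if $d=1$, and as a unit otherwise.
- Finite fields.

The number of quotients equal to $\Lambda/p\Lambda$ is the length of the localization of $M_k$ at $p\Lambda$. As $t^s-1$ is invertible there, this length is $\operatorname{ord}_p\nu$ for $k=2$, and $0$ otherwise.

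By the snake lemma, the kernel $M_k[\Phi_\ell]$ of $\Phi_\ell$ has bounded order. Also, $\log|M_k/\Phi_\ell M_k|$ equals $(\ell-1)\log\nu+O(\log\ell)$ for $k=2$, and $O(\log\ell)$ otherwise. The exact sequence
$$0\to M_k/\Phi_\ell M_k\to H_k(\overline C/\Phi_\ell)\to M_{k-1}[\Phi_\ell]\to0$$
gives the same estimates for the finite group $H_k(\overline C/\Phi_\ell)$. Since $t^s-1$ divides $\ell$ modulo $\Phi_\ell$, this group is killed by $(\nu\ell^b)^2$.

Finally, the factorization $t^\ell-1=(t-1)\Phi_\ell$ gives an exact sequence
$$H_{k+1}\bigl(\overline C/(t-1)\bigr)\to H_k(\overline C/\Phi_\ell)\to H_k(G'_\ell;\mathbb Z)\to H_k\bigl(\overline C/(t-1)\bigr).$$
The two outer groups are finitely generated and independent of $\ell$. By the bound on the exponent, the image of the first map has order $\ell^{O(1)}$. The image of the second map has bounded index in $\operatorname{tors}H_k(G'_\ell;\mathbb Z)$. The proposition follows. ∎

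### Step 5: the chain

Enumerate the nontrivial elements of $G$ as $g_1,g_2,\dots$, and put $G_0=G$ and $\Gamma_0=\Gamma$. Suppose that $G_{i-1}$ is normal of finite index, with $G_{i-1}\cap\Gamma=\Gamma_{i-1}$.

Choose a characteristic subgroup $\mathcal N_i$ of finite index in $\mathcal A_i$ that contains none of the nontrivial elements among $\pi_i(g_1),\dots,\pi_i(g_i)$. Then
$$G'=G_{i-1}\cap\pi_i^{-1}(\mathcal N_i)$$
is normal of finite index in $G$, and $G'\cap\Gamma=\Gamma_i$.

Put $G_i=G'_\ell$, with $\ell$ so large that the error terms in Proposition 3.3, divided by $[G:G_i]$, are less than $1/i$. Only finitely many degrees are involved. We still have $G_i\cap\Gamma=\Gamma_i$, because $\chi(\Gamma)=0$. By (3.2), the $G_i$ have trivial intersection. This completes the proof of Theorem 3.1. ∎

## 4. Kronecker's theorem for the Heisenberg group

We return to an arbitrary nonzero $f\in\mathbb Z\Gamma$. A cyclotomic polynomial in $q$ has determinant $1$, so such factors can be removed from $f$. Let $s$ now denote the number of lattice points of $\Delta$, and put
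$$r=s^2\log(2s),\qquad B_\Delta=2\exp(r\operatorname{diam}\Delta).$$

**Theorem 4.1.** *Let $f\in\mathbb Z\Gamma$ be divisible by no cyclotomic polynomial in $q$. The following are equivalent:*

1. *$\det f=1$.*
2. *For every root of unity $\zeta$, all coefficients of $P_\zeta$ have absolute value at most $B_\Delta$.*
3. *$P_\zeta=f(1,X,Y)$ for every $\zeta$ of prime order $p>2B_\Delta$.*
4. *$P_\zeta=f(1,X,Y)$ for infinitely many $\zeta$ of prime order.*

We first establish a congruence that holds for every $f$.

**Lemma 4.2.** *If $\zeta$ has odd prime order $p$, then $P_\zeta\equiv f(1,X,Y)$ modulo $p\,\mathbb Z[\zeta][X^{\pm1},Y^{\pm1}]$.*

*Proof.* In the representation (1.2), the trace of $x^iy^j$ is $p\,u^iw^j$ if $p$ divides both $i$ and $j$, and it is $0$ otherwise. So $\theta=\frac1p\operatorname{tr}$ maps $\mathbb Z\Gamma$ into $\mathbb Z[\zeta][X^{\pm1},Y^{\pm1}]$.

Let $\varepsilon_k$ be the $k$-th elementary symmetric function of the eigenvalues of $f$. It lies in the same ring, and $\varepsilon_p=P_\zeta$. Newton's identities read
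$$k\,\varepsilon_k=p\sum_{i=1}^k(-1)^{i-1}\varepsilon_{k-i}\,\theta(f^i).$$
For $0<k<p$ they give $\varepsilon_k\equiv0$ modulo $p$. For $k=p$ they then give $P_\zeta\equiv\theta(f^p)$.

Write $f=\sum_{g\in\Gamma}n_gg$ and expand $f^p$. The nonconstant words fall into cyclic orbits of size $p$, and $\theta$ is constant on each orbit. Hence $\theta(f^p)\equiv\sum_g n_g\,\theta(g^p)$. For $g=q^kx^iy^j$ we have
$$g^p=q^{kp+ijp(p-1)/2}x^{ip}y^{jp},$$
so $\theta(g^p)=X^iY^j$ because $p$ is odd. ∎

*Proof of Theorem 4.1.* The implication (3) ⇒ (4) is trivial.

**(1) ⇒ (2).** Let $v$ be a vertex of $\Delta$. By Lemma 2.1, $R_\omega(0)\ge\log|c_v(\omega)|$. The left side has integral $0$, and the right side has integral $m(c_v)\ge0$. So $m(c_v)=0$, and the two sides agree almost everywhere.

Fix one vertex coefficient $c$. The two inequalities of Lemma 2.1 now give
$$R_\omega(\xi)=\log|c(\omega)|+h(\xi)\qquad\text{for almost all }\omega\text{ and all }\xi.\tag{4.1}$$

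We specialize this identity at a root of unity $\zeta$ of order $N$. Write $P_\zeta=\sum_vb_vX^{v_1}Y^{v_2}$. This polynomial is nonzero by the hypothesis on $f$. For each pair $v\ne v'$ in its support, consider the strip of those $\eta\in\mathbb R^2$ for which
$$\bigl|\log|b_v/b_{v'}|+\langle v-v',\eta\rangle\bigr|\le\log(2s).$$
There are at most $s^2/2$ strips, each of width at most $2\log(2s)$. Inside the disc $|\eta|\le r$ they cover an area of at most $2r^2<\pi r^2$. Choose $\eta$ in this disc and outside all the strips.

On the torus $|X|=e^{\eta_1}$, $|Y|=e^{\eta_2}$, the largest term of $P_\zeta$ is then at least twice the sum of the absolute values of the others. So $P_\zeta$ has no zero on this torus. Setting $\xi=\eta/N$, formula (1.4) gives
$$N\,R_\zeta(\xi)\ge\max_v\bigl(\log|b_v|+\langle v,\eta\rangle\bigr)-\log2.\tag{4.2}$$

We claim that $\omega\mapsto R_\omega(\xi)$ is continuous at $\zeta$. The Laurent series of $1/P_\zeta$ converges absolutely on the torus. By the Cayley–Hamilton theorem, $f_{\zeta,\xi}$ therefore has an inverse with summable coefficients. Truncating this inverse gives a finite sum $g=\sum g_{ij}x^iy^j$ with
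$$\|1-g\,f_{\omega,\xi}\|_{\ell^1}<\tfrac12$$
for $\omega=\zeta$, and hence for all $\omega$ near $\zeta$. For these $\omega$, the spectrum of $f_{\omega,\xi}^*f_{\omega,\xi}$ lies in a fixed compact subinterval of $(0,\infty)$. On that interval the logarithm is a uniform limit of polynomials. The trace of a polynomial in $f_{\omega,\xi}^*f_{\omega,\xi}$ is continuous in $\omega$, so the claim follows.

Letting $\omega\to\zeta$ in (4.1), we find that $c(\zeta)\ne0$. This holds for every root of unity, and $m(c)=0$. By Kronecker's theorem, $c=\pm q^k$. The same limit then gives $N R_\zeta(\xi)=h(\eta)$. By (4.2),
$$|b_v|\le2e^{h(\eta)-\langle v,\eta\rangle}\le B_\Delta .$$

**(2) ⇒ (3).** Let $\zeta$ have prime order $p>2B_\Delta$. By Lemma 4.2, each coefficient of $(P_\zeta-P_1)/p$ is an algebraic integer. Apply (2) to $1$ and to the conjugates of $\zeta$. It follows that this integer has absolute value at most $2B_\Delta/p<1$ at every archimedean place. By the product formula, it is zero.

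**(4) ⇒ (1).** We use the following theorem of Avila, Jitomirskaya and Sadel [AJS, Theorem 1.5]. *The Lyapunov exponents of a real-analytic, not necessarily invertible, matrix cocycle over a circle rotation are jointly continuous in the rotation and the cocycle, at every irrational rotation.* The approximating rotations may be rational.

Apply this to the Laurent polynomial matrix $a_dA$. Since $m(a_d(\omega,\cdot))$ is continuous, the function $\Theta$ is continuous at each $\omega$ that is not a root of unity, apart from the finitely many points discarded in §2.

By Galois conjugation, the identity in (4) holds for all primitive $p$-th roots of unity, for infinitely many $p$. Given $\omega$ as above, we can therefore choose such roots $\zeta_p$ tending to $\omega$. By Lemma 2.2,
$$R_\omega(0)\le\Theta(\omega)=\lim_p\Theta(\zeta_p)\le\lim_p\frac{m(f(1,X,Y))}{p}=0.$$
Thus $\det f\le1$ by (1.4), and $\det f\ge1$ by Lemma 2.1. ∎

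**Remark 4.3.** For $f\in\mathbb Z[x]$, condition (3) says that raising to the $p$-th power permutes the roots of $f$, as in Kronecker's theorem. In general the condition allows more. For $f=1+x+y$ and odd $p$ we have $P_\zeta=1+X+Y$. So $\det f=1$, although the commutative polynomial $1+X+Y$ has positive Mahler measure.

Conversely, a single prime $p>2B_\Delta$ at which the identity fails certifies positive entropy. By (4), when the entropy is positive all but finitely many primes give such a certificate.
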